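# The free energy of the determinantal Coulomb gas with soft edges and hard walls

Claude

*Autonomous unpublished manuscript*

**Abstract.** We find the large-$n$ expansion, including the constant term, of the partition function of the random normal matrix model for a general smooth potential with a connected, smoothly bounded droplet. No symmetry or analyticity is assumed. Each boundary component may be a soft edge, a hard wall, or a soft/hard edge. For soft edges this proves the conjectures of Jancovici–Manificat–Pisani and Zabrodin–Wiegmann at $\beta=2$. For hard walls it gives, up to a factor $1+o(1)$, the probability that an arbitrary smooth Jordan domain in the bulk contains no eigenvalue.

## 1. Introduction

Write $dA=d^2z/\pi$, $\Delta=\partial\bar\partial$ and $\oint f=\frac1{2\pi}\int f\,|dz|$. For a weight $\varphi$ put
$$Z_N(\varphi)=\frac1{N!}\int_{\mathbb C^N}\prod_{i<j}|z_i-z_j|^2\prod_je^{-\varphi(z_j)}dA(z_j).$$
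We study $Z_n(nQ)$. A hard wall is imposed by setting $Q=+\infty$ on the forbidden region.

### 1.1 Previous results

Ameur, Charlier, Cronvall and Lenells [1] set up the hard wall model for general potentials and walls. They obtain precise expansions in a rotation-invariant case, where $Z_n$ factorizes. The best previous results on $Z_n$ known to us are the following.

* **Soft edges.** For general $Q$ the expansion is known through order $n$ [2, 3]. The $\log n$ term was conjectured by Jancovici, Manificat and Pisani [4], and the constant term by Zabrodin and Wiegmann [5]. These conjectures have been proved for radial potentials [6, 7] and for quadratic potentials with one point charge [8, 9]. The analogue on closed surfaces, where there is no edge, is known [10].
* **Hard walls and hole probabilities.** Precise expansions are known for radial potentials with concentric circular walls [11–14]. For general shapes only the $n^2$ term is known, even for the Ginibre ensemble [15, 16]. Local hard edge universality is proved in [17], and the gas on a Jordan domain with no external field is treated in [18].

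### 1.2 Setting

Let $Q:\mathbb C\to\mathbb R\cup\{+\infty\}$ be lower semicontinuous, with $\liminf_{z\to\infty}Q/\log|z|^2>1$. The equilibrium measure $\sigma$ minimizes $\iint\log\frac1{|z-w|}d\sigma d\sigma+\int Q\,d\sigma$ over probability measures. Let $I$ be the minimum and $S=\operatorname{supp}\sigma$. Let $\check Q=\ell+\int\log|\cdot-w|^2d\sigma(w)$, where the constant $\ell$ makes $\check Q\le Q$ with equality on $S$.

We call $Q$ **regular** if the following hold.

1. $S$ is the closure of a connected domain with $C^\infty$ boundary, $Q|_S$ is $C^\infty$, and $B:=\Delta Q>0$ on $S$.
2. $d\sigma=B1_S\,dA+\rho\,|dz|/2\pi$, where $\rho$ is a function on $\partial S$.
3. Each component $U$ of $\hat{\mathbb C}\setminus S$ is of one of three types.
   * *Soft:* $Q$ is smooth near $\partial U$, $Q>\check Q$ in $U$, and $\rho=0$ on $\partial U$.
   * *Soft/hard:* $Q=+\infty$ in $U$, and $\rho=0$ on $\partial U$.
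   * *Hard:* $Q=+\infty$ in $U$, and $\rho>0$ on $\partial U$.

Let $\chi$ be the Euler characteristic of $S$, $\partial_\nu$ the outward normal derivative, and $\kappa$ the boundary curvature, so that $\oint_{\partial S}\kappa=\chi$.

For each $U$, let $z(\zeta)$ map the half-cylinder $\{\zeta=y+i\theta:y>0,\ \theta\in\mathbb R/2\pi\mathbb Z\}$ conformally onto $U$ minus a point. If $U$ is unbounded, we require $z\sim ce^{\zeta}$ with $c>0$ and set $\varepsilon_U=1$. Otherwise the omitted point is arbitrary and $\varepsilon_U=-1$. Let $\langle\cdot\rangle$ be the average in $\theta$, taken at $y=0$ for functions on the cylinder. Put
$$g=\log|z_\zeta|,\qquad\mathcal N=|\partial_\theta|,\qquad\mathcal D(f)=\langle f\mathcal Nf\rangle,\qquad \mathcal P_U(u)=\mathcal D(u+g)-2\varepsilon_U\langle u+g\rangle .$$
Let $f^H$ denote bounded harmonic extension to $U$. On $y=0$ we have $f^H_y=-\mathcal Nf$ and $g_y=\varepsilon_U-\mathcal Ng$. Also $\oint_{\partial U}\kappa f=\langle fg_y\rangle$. Hence
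$$\mathcal P_U(u)=\mathcal P_U(0)+\tfrac12\int_U|\nabla u^H|^2dA-2\oint_{\partial U}\kappa u.\tag{1.1}$$

We need five universal constants. Put
$$M(x)=\int_0^\infty e^{-s^2/2-xs}ds,\qquad M_\infty(x)=\sqrt{2\pi}\,e^{x^2/2},\qquad\mu(x)=\frac{x^2+2}{M(x)}-x^3-3x,$$
and define $c_*=\zeta'(-1)-\frac1{12}\log2\pi$ (Riemann's zeta function) and
$$\gamma_-=\int_{-\infty}^0\log\frac M{M_\infty}\,dx,\quad\gamma_+=\int_0^\infty\log(xM)\,dx,\quad\alpha_-=\int_{-\infty}^0\frac{x^2+2}M\,dx,\quad\alpha_+=\int_0^\infty\mu\,dx .$$
Set $L=\log(nB/2\pi)$ and attach the following data to $U$.

| type | $u_U$ | $\gamma_U$ | $\alpha_U$ |
|---|---|---|---|
| soft | $L/2$ | $0$ | $0$ |
| soft/hard | $L/2+\log2$ | $\gamma_-$ | $\alpha_-$ |
| hard | $\log n\rho$ | $\gamma:=\gamma_-+\gamma_+$ | $\alpha:=\alpha_-+\alpha_+$ |

We write $\tilde O(X)$ for $O(X\log^Cn)$.

### 1.3 Results

**Theorem 1.** *For regular $Q$ we have $\log Z_n(nQ)=\mathfrak F_n(Q)+\tilde O(n^{-1/2})$, where, with $0\log0=0$,*
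$$\mathfrak F_n=-n^2I-\frac n2\int_SLB\,dA+n\oint_{\partial S}\rho(1-\log n\rho)+\frac1{48}\int_S|\nabla L|^2dA+\chi c_*+\sum_U\mathfrak B_U,$$
$$\mathfrak B_U=\frac{\mathcal P_U(u_U)}4-\frac{\mathcal P_U(0)}6+\oint_{\partial U}\Big[\frac{\kappa L}6-\frac{\partial_\nu L}{16}+\gamma_U\sqrt{nB}+\frac{\alpha_U}{12}(2\kappa+\partial_\nu L)+1_{\rm hard}\frac B\rho\Big].$$
*If all components are soft, the error is $\tilde O(n^{-1})$.*

By (1.1), the soft case reads as follows.

**Corollary 2 (Zabrodin–Wiegmann expansion).** *If all components are soft, then*
$$\begin{aligned}\log Z_n(nQ)={}&-n^2I-\frac n2\log\frac n{2\pi}-\frac n2\int\log B\,d\sigma-\frac\chi{12}\log n+\chi\zeta'(-1)+\frac1{12}\sum_U\mathcal P_U(0)\\&-\oint_{\partial S}\Big[\frac{\kappa\log B}{12}+\frac{\partial_\nu\log B}{16}\Big]+\frac1{48}\int_S|\nabla\log B|^2dA+\frac1{32}\int_{S^c}|\nabla(\log B)^H|^2dA+\tilde O(n^{-1}).\end{aligned}$$

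Up to an additive constant, $\frac1{12}\mathcal P_U(0)$ is the Polyakov–Alvarez expression for $-\frac12\log\det_\zeta\Delta_U$, as predicted in [5]. For constant $B$ the formula reduces to the one in [9], where the partition function is $n!\,Z_n$.

**Corollary 3 (hole probabilities).** *Let $Q$ be regular, and let $\Omega$ be a smooth Jordan domain with $\overline\Omega\subset\operatorname{int}S$ and Green function $G_\Omega$. Let $\rho|dz|/2\pi$ be the balayage of $\sigma|_\Omega$ onto $\partial\Omega$. Then*
$$\log\mathbb P(\text{no points in }\Omega)=-n^2\iint G_\Omega\,d\sigma d\sigma-\frac{\sigma(\Omega)}2n\log n+C_3n+\gamma\sqrt n\oint_{\partial\Omega}\sqrt B+\frac13\log n+C_6+\tilde O(n^{-1/2}),$$
*where, with $\nu$ and $\kappa$ referring to $S\setminus\Omega$,*
$$C_3=\sigma(\Omega)+\frac12\int_\Omega\log\frac B{2\pi}\,d\sigma-\oint_{\partial\Omega}\rho\log\rho,$$
$$\begin{aligned}C_6={}&\frac{\log2\pi}4-\zeta'(-1)-\frac\alpha6+\frac{\mathcal P_\Omega(\log\rho)}4-\frac{\mathcal P_\Omega(0)}6-\frac1{48}\int_\Omega|\nabla\log B|^2dA\\&+\oint_{\partial\Omega}\Big[\frac{\kappa\log B}6+\Big(\frac\alpha{12}-\frac1{16}\Big)\partial_\nu\log B+\frac B\rho\Big].\end{aligned}$$

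*Proof.* Setting $Q=+\infty$ on $\Omega$ replaces $\sigma|_\Omega$ by its balayage and raises $I$ by the Green energy. Hopf's lemma gives $\rho>0$, so the new potential is regular. Subtract the two expansions. ∎

The theorem also covers the general setting of [1], a gas confined to a smooth Jordan domain inside its droplet. There it yields exponential moments of smooth statistics, and hence a central limit theorem.

**Corollary 4.** *If all components are hard and $f\in C^\infty(S)$ is real, then*
$$\begin{aligned}\log\mathbb Ee^{\sum f(z_j)}={}&n\int f\,d\sigma+\frac12\int_S(L+1)\Delta f\,dA-\frac12\oint_{\partial S}\partial_\nu(f-f^H)\log n\rho\\&+\frac18\int_S|\nabla f|^2dA+\frac18\int_{S^c}|\nabla f^H|^2dA+\tilde O(n^{-1/2}).\end{aligned}$$

*Proof.* Apply Theorem 1, with the uniformity stated below, to $Q-f/n$. The droplet is unchanged, $B$ changes by $-\Delta f/n$, and $\rho$ changes by $\partial_\nu(f-f^H)/2n$. ∎

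Disconnected droplets, singular boundaries and $\beta\ne2$ are not treated.

### 1.4 Method and conventions

$Z_n$ is a product of norms of orthogonal polynomials. Hedenmalm and Wennman [19] describe these polynomials when the droplet of the corresponding mass is bounded by an analytic Jordan curve. In general the intermediate droplets become singular, change topology, or cross the wall.

We avoid these events. A screening argument lets us change $B$ inside $S$ at a known cost (§2). We then choose $B$ so that the intermediate droplets foliate $S$, following the "designer potentials" of Ross and Witt Nyström [20]. For such potentials the norms can be computed and summed (§§3–4). A general wall density is reached by letting the number of particles tend to infinity at fixed weight (§5). Holes are added by decoupling and inversion (§6).

The sub-mean-value inequality slightly inside $S$ and the maximum principle bound the one-point function by $e^{o(n)}e^{-n(Q-\check Q)}$. So setting $Q=+\infty$ outside a thin collar around each soft edge changes $\log Z_n$ by $O(e^{-cn})$. From now on $\Sigma=\{Q<\infty\}$ is compact and $Q|_\Sigma$ is smooth.

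All estimates below are uniform when $S$, $\Sigma$ and the edge types are fixed and $Q$ ranges over a $C^\infty(\Sigma)$-compact set of regular potentials. We write $\mathcal E_n(Q)=\log Z_n(nQ)-\mathfrak F_n(Q)$. This is unchanged when a constant is added to $Q$.

## 2. The bulk

We use Hörmander's estimate [21, Ch. VIII] in the following form.

**(H)** *Let $\check\varphi$ be subharmonic on $\mathbb C$, with $\Delta\check\varphi\ge c>0$ near the compact support of $f$. Then $\bar\partial\eta=f$ has a solution with $\int|\eta|^2e^{-\check\varphi}\le c^{-1}\int|f|^2e^{-\check\varphi}$.*

If $\check\varphi\le(N+1)\log|z|^2+O(1)$ at infinity, this solution is $O(|z|^{N-1})$.

Let $\check\varphi$ be subharmonic with this growth, and let $\varphi\ge\check\varphi$. Suppose that on an open set $\mathcal O$ the weight $\varphi=\check\varphi$ is smooth, with $\Delta\varphi\ge cn$. Let $P$ be the orthogonal projection of $L^2(e^{-\varphi}dA)$ onto the polynomials of degree $<N$, and let $K$ be the correlation kernel. The next estimate is of a standard type; compare [22].

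**Lemma 5.** *Let $h$ be smooth and real, with $\nabla h$ compactly supported in $\mathcal O$, $|\nabla h|\le1$ and $|\Delta h|\le\sqrt n$. For small fixed $\epsilon>0$ put $\varpi=e^{\epsilon\sqrt n\,h}$. Then $P$ is bounded on $L^2(\varpi e^{-\varphi})$, uniformly in $n$.*

*Proof.* Let $p=Pf$. Apply (H) with the weight $\check\varphi+\log\varpi$ to solve $\bar\partial\eta=p\,\bar\partial\varpi$. This gives $\|\eta\|_{1/\varpi}\le C\epsilon\|p\|_\varpi$. The function $\varpi p-\eta$ is a polynomial of degree $<N$, so it is orthogonal to $p-f$. Hence $\|p\|_\varpi^2\le C\epsilon\|p\|_\varpi^2+(1+C\epsilon)\|f\|_\varpi\|p\|_\varpi$. ∎

Call a weight $\varphi=kQ_*$ **closed, of mass $k$,** if $Q_*$ is smooth, $Q_*-\log|z|^2$ is smooth at $\infty$, and $\Delta Q_*\,dA$ is a positive area form on $\hat{\mathbb C}$. Take $N=k-1$ and $L=\log(\Delta\varphi/2\pi)$. The Bergman kernel expansion for $\mathscr O(k)$ twisted by the canonical bundle [23, 24] states that
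$$K(z,z)=\Delta\Big(\varphi+\frac L2+\frac{\Delta L}{6\Delta\varphi}\Big)+O\big(k^{-2}(1+|z|^2)^{-2}\big),\tag{2.1}$$
uniformly for $Q_*$ in compact families. We need the following known consequence (compare [10]) in our normalization.

**Lemma 6.** *Let $\varphi=k\log|z|^2+\ell_\varphi+o(1)$ be closed. Let $\mathcal I$ be the weighted energy of $\Delta\varphi\,dA$ in the field $\varphi$. Then*
$$\log Z_{k-1}(\varphi)=-\mathcal I+\ell_\varphi-\tfrac12\int L\Delta\varphi\,dA+\Lambda+2c_*+\tfrac14+O(k^{-1}),$$
$$\Lambda=\lim_{r\to\infty}\Big[\frac1{48}\int_{|z|<r}|\nabla L|^2dA+\frac13L(r)+\frac23\log r\Big].$$

*Proof.* Vary $\varphi$ by $\psi\in C^\infty(\hat{\mathbb C})$, and recall that $L+4\log|z|$ is smooth at infinity. The variations of the first four terms are
$$-\int\psi\Delta\varphi,\qquad\psi(\infty),\qquad-\tfrac12\int\psi\Delta L-\psi(\infty),\qquad-\tfrac16\int\psi\,\Delta\frac{\Delta L}{\Delta\varphi}.$$
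The variation of $\log Z$ is $-\int\psi K(z,z)dA$. By (2.1) and linear interpolation, it suffices to check $\varphi=k\log(1+|z|^2)$.

In that case $Z_{k-1}=G(k)^2/\Gamma(k)^{k-1}$, where $G$ is Barnes' function. Also $\mathcal I=k^2/2$, $\ell_\varphi=0$, $\int L\Delta\varphi=k\log\frac k{2\pi}-2k$ and $\Lambda=\frac13\log\frac k{2\pi}-\frac13$. The claim follows from Stirling's formula and
$$\log G(k+1)=\tfrac{k^2}2\log k-\tfrac34k^2+\tfrac k2\log2\pi-\tfrac1{12}\log k+\zeta'(-1)+O(k^{-2}).\tag{2.2}$$ ∎

**Proposition 7 (screening).** *Let $S$ be simply connected. Let $f\in C^\infty(\mathbb C)$ be real and supported in $S$, with $\int f\,dA=0$ and $B+f>0$ on $S$. Put $\psi=\int\log|\cdot-w|^2f(w)dA(w)$. Then $\mathcal E_n(Q+\psi)=\mathcal E_n(Q)+O(n^{-1})$.*

*Proof.* Let $d=n^{-1/4}$. We first show that if the disc $D(w,d)$ lies in $S$, then
$$\int\frac{K(z,z)}{w-z}dA(z)=\partial\Big(nQ+\frac L2+\frac{\Delta L}{6nB}\Big)(w)+O(n^{-2}).\tag{2.3}$$
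Differentiating the integral that defines the one-point function gives Ward's identity (compare [25]):
$$\int\frac{K(z,z)}{w-z}dA(z)-\partial\varphi(w)=\partial_z\log|K(z,w)|^2\Big|_{z=w}+\int\frac{|K(z,w)|^2}{K(w,w)(w-z)}dA(z).\tag{2.4}$$
Extend $B\,dA$ from $S$ to a positive area form of integer mass on the sphere. Then $n$ times its potential is a closed weight, which differs from $nQ$ on $S$ by a harmonic function. For this closed weight, (2.1) shows that (2.4) equals $\partial(L/2+\Delta L/6nB)+O(n^{-2})$. So it suffices to show that the right side of (2.4) is the same for both ensembles, up to $O(n^{-\infty})$.

Identify the two weights on $D(w,d)$ by a holomorphic multiplier. Weighted evaluation at $w$ of holomorphic functions is represented by a function $e_w$ supported in $D(w,n^{-1/2})$, of norm $O(\sqrt n)$. The two weighted reproducing kernels at $w$ are $k_i=P_ie_w$, $i=1,2$. By Lemma 5 they have norm $O(n^{-\infty})$ outside $D(w,d/4)$.

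Let $\vartheta$ be a cutoff in $D(w,d)$ equal to $1$ on $D(w,d/2)$. By (H), $\vartheta k_1$ is within $O(n^{-\infty})$ of the range of $P_2$. Hence, up to $O(n^{-\infty})$,
$$(\vartheta k_1,k_2)=(\vartheta k_1,e_w)=\|k_1\|^2 .$$
The same holds with the indices exchanged, so $\int\vartheta|k_1-k_2|^2e^{-nQ}=O(n^{-\infty})$. Cauchy estimates give weighted $C^1$ closeness on $D(w,d/4)$. Since $K(w,w)\asymp n$, this proves (2.3).

The potential $Q_s=Q+s\psi$, $0\le s\le1$, is regular with density $B_s=B+sf$. It has the same $S$, $\rho$ and $\mathfrak B_U$ as $Q$, because $f$ vanishes to infinite order on $\partial S$. We have
$$\frac d{ds}\log Z_n=-n\iint f(w)\log|z-w|^2K(z,z)\,dA(z)dA(w).$$
Split $f$ into two functions of mean zero, one uniformly $O(n^{-\infty})$ and one supported at distance at least $d$ from $\partial S$. On that set, (2.3) determines the $z$-integral up to an additive constant. Therefore
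$$\frac d{ds}\log Z_n=-\int f\Big(n^2Q_s+\frac n2L_s+\frac{\Delta L_s}{6B_s}\Big)dA+O(n^{-1})=\frac d{ds}\mathfrak F_n(Q_s)+O(n^{-1}).\qquad∎$$

## 3. Norms of orthogonal polynomials

In §§3–5, $S$ is simply connected and $\tau=\int_SB\,dA$. Thus $\tau=1$ unless the edge is hard. Let $H_j$ be the minimum of $\int|p|^2e^{-nQ}dA$ over monic $p$ of degree $j-1$. Then $Z_N(nQ)=H_1\cdots H_N$. We always write $t=j/n$.

Suppose $\mathsf t:S\to[0,\tau]$ is smooth, equals $\tau$ on $\partial S$, equals $|z-z_0|^2$ near a point $z_0$, and has no other critical point. Put $S_t=\{\mathsf t\le t\}$, so that $S_t=S$ for $t\ge\tau$. Let $y_t^+$ be the coordinate $y$ of the exterior of $S_t$, extended by zero. Then $2\Delta y_t^+dA=\omega_t$ is harmonic measure from infinity.

We call $Q$ **foliated** if $Q=2\int_0^\tau y_s^+\,ds$ on $S$ for such a function $\mathsf t$. In that case
$$B\,dA=\int_0^\tau\omega_s\,ds,\qquad\rho=(1-\tau)e^{-g},\qquad Q=|z-z_0|^2\ \text{ near }z_0 .$$

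For foliated $Q$ and $t\le1$ put $\check Q_t=2\int_0^ty_s^+ds$. For any $Q$ with a hard edge and $t\ge1$ put $\check Q_t=\check Q+2(t-1)y^+$, where $y^+$ belongs to $S$. In both cases $\check Q_t=t\log|z|^2+\ell_t+o(1)$ is a subharmonic minorant of $Q$, and $\sigma_t=\Delta\check Q_t\,dA$ is the equilibrium measure of mass $t$. Its energy $I(t)$ satisfies
$$I'(t)=\ell_t,\qquad\ell_t'=-2\langle g\rangle_{\partial S_t}.\tag{3.1}$$

Given a smooth Jordan curve $\Gamma$, extend its exterior coordinates smoothly to a collar $-y_0\le y<0$. Do the same with harmonic and holomorphic functions given on $y\ge0$. The Cauchy–Riemann equations then hold up to $O(|y|^\infty)$. Put
$$b=Be^{2g},\qquad\lambda=L+2g=\log\frac{nb}{2\pi},\qquad R=Q-2ty-Q^H,$$
and define $\ell_\Gamma$ by $2ty+Q^H=t\log|z|^2+\ell_\Gamma+o(1)$. On $y=0$ we have $R=0$, and $R_{yy}+R_{\theta\theta}=4b$ holds there to infinite order.

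Fix a small $t_0>0$ and large constants $A\gg A'$. Put $d_n=\sqrt{(\log n)/n}$. "Removing the wall" means extending $Q$ smoothly to the collar $0\le y\le y_0$ of $\partial S$. We consider three situations, each with an interval $J$ of values of $y$.

* **(A)** $Q$ is foliated, $t_0\le t\le\tau$ and $\Gamma=\partial S_t$. Either there is no wall, or $t\le\tau-Ad_n$. Here $R=2by^2+O(y^3)$ and $J=[-A'd_n,A'd_n]$.
* **(B)** $Q$ is foliated with a wall, $\Gamma=\partial S$, $t\le1$, and $T:=t-\tau\ge-Ad_n$. Here $R=-2Ty+2by^2+O(y^3)$ and $J=[-y_0,0]$. For $T\le0$ we also allow the wall to be removed, and then $J=[-y_0,y_0]$.
* **(C)** $Q$ has a hard edge, $\Gamma=\partial S$, and $t\ge1$ is arbitrarily large. Here $R=-2r_ty+2by^2+O(y^3)$ and $J=[-y_0,0]$, where
$$r_t=\rho e^g+t-1=t-\tfrac12(Q_y+\mathcal NQ).$$

The Taylor coefficients are evaluated at $y=0$. We have $\ell_\Gamma=\ell_t$, except in (B) with $T<0$. Set
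$$m(\theta)=\int_Je^{-nR}dy,\qquad\delta=\big(\sqrt n+n(t-\tau)_+\big)^{-1}.$$

**Proposition 8.** *In (B) and (C),*
$$\log H_j=-n\ell_\Gamma+\langle\log2m\rangle+\frac1{4n}\partial_t\mathcal D(\log m)+\tilde O(\delta^2).\tag{3.2}$$
*In (A), with $v=1/(2b)$,*
$$\log H_j=-n\ell_t-\frac{\langle\lambda\rangle}2+\frac{a(t)}n+\tilde O(n^{-2}),\qquad a=\Big\langle v\Big[\frac{(\mathcal N\lambda)^2}{16}+\frac{\lambda_y\mathcal N\lambda}8-\frac{\lambda_{yy}}{16}+\frac{\lambda_y^2}{24}\Big]\Big\rangle.\tag{3.3}$$

*Proof.* Let $G$ be the bounded harmonic function with boundary values $\frac12\log(2nb/\pi)$ in (A), and $-\log m$ in (B) and (C). Put
$$W=e^{G-nR},\qquad\mathfrak m(\theta)=\int_JW\,dy.$$
Under the probability measure $e^{-nR}dy/m$, the $k$-th absolute moment of $y$ is $\tilde O(\delta^k)$. The $\theta$-derivatives of $nR$ are $O(ny^2)$ in (A) and (B), and $O(n|y|)$ in (C). Hence all derivatives of $G$ are $\tilde O(1)$. It follows that $W$ is log-concave in $y$ on $J$, and that
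$$W\le j^Ce^{-cjy^2}\ \text{ on }\Sigma\cap\{y\ge-y_0\},\qquad W|_{y=0}\ge j^{-C}.\tag{3.4}$$

Let $E=\exp(j\zeta+\mathfrak h/2)$, where $\mathfrak h$ is holomorphic for $y>0$, real at infinity, and $\operatorname{Re}\mathfrak h=nQ^H+G$. Then $|E|^2e^{-nQ}=W$. At infinity $E\sim e^{\beta_j/2}z^j$, where $\beta_j=n\ell_\Gamma+\langle G\rangle$.

*Upper bound.* As in [19], we correct a quasipolynomial. Let $q=\vartheta E/z_\zeta$, where the cutoff $\vartheta$ rises from $0$ to $1$ on $[-y_0,-y_0/2]$. Then $\bar\partial q$ is supported on or inside $\Gamma$. By (3.4), its norm is $O(j^{-\infty})$.

Apply (H) with $\check\varphi=(1-1/j)n\check Q_t+\log(1+|z|^2)$. This weight is at most $nQ+O(1)$ everywhere. Inside $\Gamma$ it is at least $nQ-O(\log j)$, since $Q-\check Q_t$ is zero there, or $O(T^2)$ in (B) with $T<0$. The solution of $\bar\partial\eta=\bar\partial q$ therefore has norm $O(j^{-\infty})$, and it is $O(|z|^{j-2})$ at infinity. The polynomial $q-\eta$ gives
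$$e^{\beta_j}H_j\le2\langle\mathfrak m\rangle+O(j^{-10}).\tag{3.5}$$

*Lower bound.* Let $\xi$ be smooth on the strip $y\in J$, equal to $0$ on its lower edge and $1$ on its upper edge. Assume $|\xi|+|\nabla\xi|\le j^CW$ for $y\le0$. For monic $p$ of degree $j-1$, Stokes' formula gives
$$e^{-\beta_j/2}=\frac1{2\pi i}\int_{y=\max J}\frac pE\,dz=\int_{y\in J}p\,\bar\partial(\xi/E)\,dA .$$
Apply Cauchy–Schwarz, and use (3.4) to discard the $O(|y|^\infty)$ terms:
$$\frac2{e^{\beta_j}H_j}\le\Big\langle\int_J\frac{|\xi_y+i\xi_\theta|^2}W\,dy\Big\rangle+O(j^{-10}).\tag{3.6}$$
The functions $\xi$ below satisfy the assumption. Indeed, log-concavity and (3.4) give $W(y')\le j^CW(y)$ for $y'\le y\le0$.

We also use the inequality
$$\int_J\frac{F^2}W\,dy\le\tilde O(\delta^2)\int_J\frac{F_y^2}W\,dy\qquad\text{if }F=0\text{ at both ends of }J.\tag{3.7}$$
To prove it, write $F/W=k_y$, integrate $\int Fk_y$ by parts, and apply Poincaré's inequality to $k$. For a log-concave probability measure on the line, the Poincaré constant is at most $12$ times the variance [26].

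*Cases (B) and (C).* We have $G=-\log m+y\mathcal N\log m+\tilde O(y^2)$, and the mean of $y$ under $e^{-nR}dy/m$ is $\partial_t\log m/2n$. Hence
$$\mathfrak m=1+\frac1{2n}(\partial_t\log m)\,\mathcal N\log m+\tilde O(\delta^2)=1+\tilde O(\delta).$$
Take $\xi=\xi_0:=\mathfrak m^{-1}\int_{\min J}^yW$. By (3.7), $\int\xi_{0,\theta}^2/W=\tilde O(\delta^2)$. So the right side of (3.6) is $\langle1/\mathfrak m\rangle+\tilde O(\delta^2)=1/\langle\mathfrak m\rangle+\tilde O(\delta^2)$. Together with (3.5), this proves (3.2).

*Case (A).* The equation for $R$ gives
$$R=2by^2+c_3y^3+c_4y^4+O(y^5),\qquad c_3=\tfrac23b\lambda_y,\quad c_4=\tfrac b6(\lambda_{yy}+\lambda_y^2-\lambda_{\theta\theta}-\lambda_\theta^2).$$
With $V=1/(4nb)$, Laplace's method yields
$$\mathfrak m=1+\tfrac12(G_{yy}+G_y^2)V-3n(c_4+c_3G_y)V^2+\tfrac{15}2n^2c_3^2V^3+O(n^{-2}).$$
Substitute $G_y=-\mathcal N\lambda/2$ and $G_{yy}=-\lambda_{\theta\theta}/2$, and use $\langle v\lambda_{\theta\theta}\rangle=\langle v\lambda_\theta^2\rangle$. The result is $\langle\mathfrak m\rangle=1+a/n+O(n^{-2})$.

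Now take $\xi=\xi_0+i\xi_1$, where $\xi_1=\lambda_\theta W/(8nb)$ is cut off near the ends of $J$. For large $A'$ the cutoff costs $O(n^{-10})$. We have
$$\xi_y+i\xi_\theta=(W/\mathfrak m-\xi_{1,\theta})+iF,\qquad F=\xi_{0,\theta}+\xi_{1,y}.$$
On $J$,
$$\partial_\theta\log(W/\mathfrak m)=\tfrac12\lambda_\theta-2nb\lambda_\theta y^2+\tilde O(n^{-1/2}),\qquad W_{yy}/W=16n^2b^2y^2-4nb+\tilde O(\sqrt n).$$
The leading terms of $F_y$ therefore cancel, and $\int F_y^2/W=\tilde O(n^{-1})$. By (3.7), $\int F^2/W=\tilde O(n^{-2})$.

Next, $\xi_{1,\theta}=\tilde O(n^{-1})W$, $\langle\int\xi_{1,\theta}\,dy\rangle=0$ and $\mathfrak m=1+O(n^{-1})$. So the real part contributes $1/\langle\mathfrak m\rangle+\tilde O(n^{-2})$ to (3.6). The two bounds match, which proves (3.3). ∎

When $t=\tau=1$, this proof uses only $\check Q$ and not the foliation. Evaluating the leading term in the three cases, we find for every regular $Q$ with simply connected droplet
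$$\log H_n=-n\ell-\langle u_U+g\rangle+\tilde O(n^{-1/2}).\tag{3.8}$$
For a soft edge the error is $O(n^{-1})$.

## 4. Theorem 1 for foliated potentials

### 4.1 Soft edge

Let $\mathfrak F^{\rm s}(t)$ be the soft-edge expression $\mathfrak F_n$ formed with $S_t$ and $I(t)$.

The exterior maps of $S_t$ satisfy $\partial_tz=z_\zeta\cdot(v+i\tilde v)$, where $v+i\tilde v$ is bounded and holomorphic in $y>0$. The relation $B\,dA=\int\omega_t\,dt$ says that $v=1/(2b)$ on $y=0$. In particular $v_\theta=-v\lambda_\theta$. We claim that
$$\begin{aligned}\frac d{dt}\langle L_y\rangle&=\langle v(\lambda_{yy}+\lambda_\theta^2)\rangle,\\ \frac d{dt}\Big[\frac12\int_{S_t}|\nabla L|^2dA+4\langle(L+g)g_y\rangle\Big]&=\langle v(\lambda_y^2-3\lambda_\theta^2)\rangle,\\ \frac d{dt}\mathcal D(\lambda)&=\langle v(2\lambda_y\mathcal N\lambda+(\mathcal N\lambda)^2+3\lambda_\theta^2)\rangle.\end{aligned}\tag{4.1}$$

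Let a dot denote the $t$-derivative at fixed $z$. On $y=0$ we have $\dot g=-\mathcal Nv$ and $\dot g_y=-v_{\theta\theta}$. With gradients taken in $(y,\theta)$, the divergence theorem gives
$$\frac d{dt}\langle fh_y\rangle=\langle v\operatorname{div}(f\nabla h)+\dot fh_y+f\dot h_y\rangle .$$
The choice $(f,h)=(1,L)$ gives the first identity. The choice $(L+g,g)$ gives $\langle v(\nabla(L+g)\cdot\nabla g-\lambda_\theta^2)\rangle$. The area term has derivative $\langle v|\nabla L|^2\rangle$, and the second identity follows.

For the third, the derivative of $\lambda$ at fixed $\theta$ is $v\lambda_y+\tilde v\lambda_\theta-2\mathcal Nv$. Pair it with $2\mathcal N\lambda$, and use
$$\langle\mathcal Nv\,\mathcal N\lambda\rangle=-\langle v\lambda_\theta^2\rangle,\qquad2\langle\tilde v\lambda_\theta\mathcal N\lambda\rangle=\langle v((\mathcal N\lambda)^2-\lambda_\theta^2)\rangle .$$
The last relation holds because $(v+i\tilde v)(\mathcal N\lambda+i\lambda_\theta)^2$ extends holomorphically to $y>0$ and vanishes at infinity.

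Combining the three lines of (4.1) with coefficients $-\frac1{16},\frac1{24},\frac1{16}$ shows that $a$ is an exact derivative:
$$a=\frac d{dt}\Big[\frac{\mathcal D(\lambda)-\langle L_y\rangle}{16}+\frac1{48}\int_{S_t}|\nabla L|^2dA+\frac{\langle(L+g)g_y\rangle}6\Big].\tag{4.2}$$

By Euler–Maclaurin summation of (3.3), the increments of $\log Z_{nt}$ for $t\ge t_0$ agree, up to $\tilde O(n^{-1})$, with those of
$$-n^2\int\ell_t\,dt-\frac n2\ell_t-\frac{\ell_t'}{12}-\frac n2\int\langle\lambda\rangle dt-\frac{\langle\lambda\rangle}4+\int a\,dt.\tag{4.3}$$
Use (3.1), (4.2) and the identities
$$\tfrac14\mathcal P(L/2)=\tfrac1{16}\mathcal D(\lambda)-\tfrac14\langle\lambda\rangle,\qquad\langle g\rangle+\langle gg_y\rangle=-\mathcal P(0).$$
They show that (4.3) equals $\mathfrak F^{\rm s}(t)$ up to a constant in $t$.

It remains to fix the constant. Choose $t_0$ so that $\mathsf t=|z-z_0|^2$ on $S_{2t_0}$. Since $Q\ge\check Q_{2t_0}$ elsewhere, for $j\le nt_0+1$ we have $H_j=(j-1)!\,n^{-j}(1+O(e^{-cn}))$. The lower bound comes from restricting to the disc, and the upper bound from $p=(z-z_0)^{j-1}$. By (2.2), $\log Z_j=\mathfrak F^{\rm s}(j/n)+O(n^{-1})$ at $j=\lceil nt_0\rceil$. Hence $\mathcal E_n(Q)=\tilde O(n^{-1})$.

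### 4.2 Soft/hard and hard edges

In this subsection $b,\lambda,g$ refer to $\partial S$ unless indicated otherwise. In case (B), substitute $y=-s/(2\sqrt{nb})$ and put $x=T\sqrt{n/b}$. Then
$$-nR=-\frac{s^2}2-xs+\frac{\lambda_ys^3}{12\sqrt{nb}}+O(s^4/n).$$
Since $M'=xM-1$, we have $-M'''/M=\mu$. Therefore
$$\log2m=\log\frac{M(x)}{\sqrt{nb}}+\frac{\lambda_y\,\mu(x)}{12\sqrt{nb}}+\tilde O(\delta^2).$$
The terms of degree three and higher in $R$ change the $\theta$-derivatives of $\log m$ by $\tilde O(n\delta^3)$, and the mean of $y$ by $\tilde O(n\delta^4)$. As $n\delta^2\le1$, we may replace $\mathcal D(\log m)$ in (3.2) by $\mathcal D(\log M-\lambda/2)$. With the wall removed, the same formulas hold with $M_\infty$ and $-x^3-3x$ in place of $M$ and $\mu$.

For $-Ad_n\le T\le0$, subtract these two versions of (3.2) and add (3.3) for the potential without a wall. For $T>0$ use (3.2) directly. We obtain
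$$\log H_j=-n\ell_t+A_0(t)+A_1(t)/n+\text{error},$$
where for $t\le\tau$
$$A_0=-\tfrac12\langle\lambda\rangle_{\partial S_t}+\Big\langle\log\frac M{M_\infty}\Big\rangle,$$
$$A_1=a(t)+\frac{\sqrt n}{12}\Big\langle\frac{\lambda_y(x^2+2)}{\sqrt b\,M}\Big\rangle+\frac14\partial_t\big[\mathcal D(\log M-\tfrac\lambda2)-\mathcal D(\log M_\infty-\tfrac\lambda2)\big],$$
and for $t>\tau$
$$A_0=\Big\langle\log\frac M{\sqrt{nb}}\Big\rangle,\qquad A_1=\frac{\sqrt n}{12}\Big\langle\frac{\lambda_y\mu}{\sqrt b}\Big\rangle+\frac14\partial_t\mathcal D(\log M-\tfrac\lambda2).$$
For $T<-Ad_n$ the terms involving $M$ are negligible, so the formula holds there by (3.3). The errors sum to $\tilde O(n^{-1/2})$ over $nt_0\le j\le n$.

The function $\ell_t$ is $C^1$, and $\ell_t''$ has bounded variation. The function $A_0$ is continuous at $\tau$. Both $A_0'$ and $A_1$ have total variation $O(\sqrt n)$. So Euler–Maclaurin summation applies across $\tau$ with error $O(n^{-1/2})$. With $T=1-\tau$ it gives
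$$\begin{aligned}\log Z_n={}&\mathfrak F^{\rm s}(\tau)-n^2(I(1)-I(\tau))+nT\langle g\rangle+\tfrac12A_0(1)+\tfrac14\langle\lambda\rangle\\&+\gamma_-\langle\sqrt{nb}\rangle+\tfrac{\alpha_-}{12}\langle\lambda_y\rangle+\int_\tau^1(nA_0+A_1)\,dt+\tilde O(n^{-1/2}).\end{aligned}$$
Here the difference of the $\mathcal D$-terms for $t\le\tau$ integrates to zero, since it vanishes at $x=0$ and at $x=-\infty$. Note that $\langle\sqrt{nb}\rangle=\oint\sqrt{nB}$ and $\langle\lambda_y\rangle=\oint(2\kappa+\partial_\nu L)$.

For a soft/hard edge, $T=0$ and $\frac12A_0(1)+\frac14\langle\lambda\rangle=-\frac12\log2$. This is the formula of Theorem 1.

For a hard edge, use $\log M=-\log x-x^{-2}+O(x^{-4})$ as $x\to+\infty$. It gives $A_0(1)=-\log nT+O(n^{-1})$ and
$$\int_\tau^1(nA_0+A_1)dt=nT(1-\log nT)+\gamma_+\langle\sqrt{nb}\rangle+\frac{\langle b\rangle}T+\frac{\alpha_+}{12}\langle\lambda_y\rangle-\frac{\mathcal D(\lambda)}{16}+O(n^{-1}).$$
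Since $\rho=Te^{-g}$, we have $\frac14\mathcal P(\log n\rho)=-\frac12\log nT$ and $\oint B/\rho=\langle b\rangle/T$. The terms $\frac14\langle\lambda\rangle-\frac1{16}\mathcal D(\lambda)$ cancel $\frac14\mathcal P(L/2)$ in $\mathfrak F^{\rm s}(\tau)$. This is again the formula of Theorem 1.

## 5. Simply connected droplets

### 5.1 Changing the bulk density

**Lemma 9.** *There is a foliated potential $Q^\flat$ on $S$ whose density $B^\flat$ has integral $\tau$ and agrees with $B$ to infinite order on $\partial S$.*

*Proof.* Any function $\mathsf t$ as in §3 defines a density by $B^\flat dA=\int_0^\tau\omega_t\,dt$. It is positive, has integral $\tau$, and equals $1$ near $z_0$. It is smooth because Riemann maps depend smoothly on smooth curves. We only need to choose the jet of $\mathsf t$ on $\partial S$.

Write the leaves near $\partial S$ as graphs $y=Y(t,\theta)$, with $Y(\tau,\cdot)=0$. The condition $B^\flat=B$ reads $\partial_tY=\mathcal F(Y(t,\cdot))$. Here $\mathcal F(Y)>0$ is the $d\theta$-density of harmonic measure on the graph, divided by the $dy\,d\theta$-density of $B\,dA$ there.

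By smooth dependence, $\partial_t^k\mathcal F(Y)$ at $t=\tau$ depends only on the $\partial_t^iY(\tau,\cdot)$ with $i\le k$. So the equation determines a formal Taylor series in $t-\tau$ with smooth coefficients. Borel's lemma realizes this series. We obtain $\mathsf t$ on a collar, with $\mathsf t_y>0$ and with $B^\flat-B$ flat on $\partial S$.

To continue inward, replace $\mathsf t$ by $\vartheta\mathsf t+(1-\vartheta)(\tau+Cy)$. Here $C$ is so large that $\tau+Cy\le\mathsf t$, and $\vartheta(y)$ increases from $0$ to $1$ close to $y=0$ and equals $1$ near $y=0$. This keeps $\mathsf t_y>0$ and makes the inner leaves the curves $y=\text{const}$. Continue with a fixed foliation of the remaining disc that ends in concentric circles, suitably parametrized. The construction is uniform for $B$ in compact families. ∎

By Proposition 7 we may assume $B=B^\flat$. If $\rho=0$, then $Q$ is now foliated up to an additive constant, and §4 finishes the proof.

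If the edge is hard, then $\psi=Q-Q^\flat$ is harmonic in $S$ and smooth up to the boundary. It remains to show that
$$\mathcal E_n(Q)=\mathcal E_n(Q^\flat)+\tilde O(n^{-1}).\tag{5.1}$$

### 5.2 Changing the wall density

**Lemma 10.** *Fix a smooth weight $\varphi$ on $S$, with $\varphi=+\infty$ elsewhere. For the $N$-point ensemble, as $N\to\infty$,*
$$\mathbb E\sum\psi(z_j)=N\langle\psi\rangle+\tfrac12\langle(g-\varphi)(\psi_y+\mathcal N\psi)\rangle+o(1),$$
*uniformly for $\varphi$ in compact families.*

*Proof.* It suffices to prove this with $\psi$ replaced by a holomorphic function $h$ that is smooth on $S$. We use weighted Faber polynomials.

Let $E_j=\exp(j\zeta+\mathfrak h/2)$, where $\operatorname{Re}\mathfrak h=\varphi^H$. For $j\ge1$ let $F_j$ be the polynomial part of $E_j/z_\zeta$ at infinity, which has degree $j-1$. Put $c_j(f)=\frac1{2\pi i}\int_{\partial S}f\,dz/E_j$. Then $c_l(F_j)=\delta_{lj}$. For holomorphic $f$ smooth on $S$, Cauchy's formula gives $f=\sum_{l\ge1}c_l(f)F_l$.

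Let $\vartheta$ be a collar cutoff. The Cauchy–Pompeiu formula gives $F_j=\vartheta E_j/z_\zeta+O(j^{-\infty})$ on $S$. In particular $\|F_j\|=O(j^{-1/2})$. Since $1/E_j=\bar E_je^{-\varphi}$ on $\partial S$, Stokes' formula gives, for every polynomial $p$,
$$c_j(p)=\int_Sp\,\bar\partial(\vartheta\bar E_je^{-\varphi})\,dA=j\,(p,F_j)+O(j^{-1/2})\|p\|.$$
Thus $|c_j(p)|\le C\sqrt j\,\|p\|$. For $l>N$ we have $c_l(PF_l)=0$, so the same identity gives $\|PF_l\|=O(l^{-3/2})$.

Next, Cauchy's formula shows that $F_jz_\zeta e^{-\mathfrak h/2}=e^{j\zeta}+k_j(\zeta)$, where
$$\sum_{j\ge1}k_j(\zeta)e^{-j\zeta'}=k(\zeta,\zeta'):=\frac{e^{(\mathfrak h(\zeta')-\mathfrak h(\zeta))/2}\,z_\zeta(\zeta)}{z(\zeta')-z(\zeta)}-\frac1{e^{\zeta'-\zeta}-1}.$$
This kernel is smooth on $y=y'=0$. Its diagonal value is
$$k(\zeta,\zeta)=\tfrac12(\mathfrak h_\zeta-z_{\zeta\zeta}/z_\zeta+1)=\tfrac12(\mathcal N+i\partial_\theta)(g-\varphi).$$
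It follows that $c_l(hF_j)=\langle h\,(e^{ij\theta}+k_j)e^{-il\theta}\rangle$ decays rapidly in $|l-j|$. Therefore
$$\mathbb E\sum h(z_j)=\sum_{j\le N}c_j(P(hF_j))=\sum_{j\le N}c_j(hF_j)+\sum_{j\le N<l}c_l(hF_j)\,c_j(PF_l).$$
The last sum is $O(1/N)$. The preceding sum is $N\langle h\rangle+\langle h\,k(\zeta,\zeta)\rangle+o(1)$. Integrate by parts and use $-ih_\theta=h_y$. ∎

*Proof of (5.1).* In case (C), expanding $m$ at the endpoint $y=0$ turns (3.2) into
$$\log H_j=-n\ell_t-\langle\log nr_t\rangle-\frac1n\Big\langle\frac b{r_t^2}\Big\rangle+\frac1{4n}\partial_t\mathcal D(\log r_t)+\tilde O(j^{-2}).$$
Let $\mathfrak F(t)$ be $\mathfrak F_n$ formed with $\sigma_t$. Its $t$-dependent part is
$$-n^2I(t)+n\langle r_t(1-\log nr_t+g)\rangle+\tfrac14\mathcal D(\log r_t)-\tfrac12\langle\log nr_t\rangle+\langle b/r_t\rangle .$$
Summing over $n<j\le N$ and using (3.1), we obtain, uniformly in $N\ge n$,
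$$\log Z_N(nQ)-\mathfrak F(N/n)=\mathcal E_n(Q)+\tilde O(n^{-1}).\tag{5.2}$$
The same holds for $Q^\flat$.

Now fix $n$ and let $t=N/n\to\infty$. The difference $r_t-r_t^\flat=-\frac12(\psi_y+\mathcal N\psi)$ is independent of $t$ and has mean zero. Hence
$$\mathfrak F(t)-\mathfrak F^\flat(t)=-n^2(I(t)-I^\flat(t))-\tfrac n2\langle g(\psi_y+\mathcal N\psi)\rangle+o(1).\tag{5.3}$$
For $\varphi=n(Q^\flat+s\psi)$ with $0\le s\le1$, Green's formula gives
$$n\,\partial_sI(t)=n\int\psi\,d\sigma_t=N\langle\psi\rangle-\tfrac12\langle\varphi(\psi_y+\mathcal N\psi)\rangle .$$
Also $\partial_s\log Z_N=-n\,\mathbb E\sum\psi(z_j)$. Integrating Lemma 10 in $s$ shows that $\log Z_N(nQ)-\log Z_N(nQ^\flat)$ equals the right side of (5.3) as well. Subtracting the two instances of (5.2) and letting $N\to\infty$ proves (5.1). ∎

Theorem 1 is now proved when $S$ is simply connected.

## 6. Droplets with holes

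### 6.1 Decoupling

Let $U_0$ be the unbounded component and $U_1,U_2,\dots$ the bounded ones. Choose disjoint compact neighbourhoods $V_i\subset\hat{\mathbb C}$ of their closures.

There is a closed potential $Q_*\ge\check Q$ of mass one that equals $Q$ outside compact subsets of the interiors of the $V_i$. To construct it, mollify $\check Q$ near $\overline{U_i}$ and glue with a cutoff inside $\operatorname{int}S$, where $\check Q$ is smooth and strictly subharmonic. Then add a small nonnegative bump that is strictly subharmonic where the cutoff equals one. For $U_0$, first subtract $\log|z-z_1|^2$ with $z_1\notin V_0$, and work in the chart $1/(z-z_1)$.

Let $\varphi_*$ be $nQ_*$ plus a fixed smooth nonnegative function that is supported in $U_0$ and equals $\log|z|^2$ near infinity. For large $n$, the weight $\varphi_*$ is closed of mass $n+1$. Let $\varphi_i$ equal $nQ$ on $V_i$ and $\varphi_*$ elsewhere. We claim that
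$$\log Z_n(nQ)=\log Z_n(\varphi_0)+\sum_{i\ge1}\log\frac{Z_n(\varphi_i)}{Z_n(\varphi_*)}+O(n^{-\infty}).\tag{6.1}$$

Interpolate by using the density $s_ie^{-nQ}+(1-s_i)e^{-\varphi_*}$ on $V_i$. All these weights dominate $n\check Q$ and equal it outside $\bigcup V_i$. Since $P$ has rank $n$, Lemma 5 gives $\iint_{V_i\times V_k}|K|^2\le Cne^{-c\sqrt n}$ for $i\ne k$. The covariance formula for determinantal processes then gives
$$|\partial_{s_i}\partial_{s_k}\log Z_n|\le\frac{Cne^{-c\sqrt n}}{s_i(1-s_i)s_k(1-s_k)} .$$
The interpolating norms on polynomials of degree $<n$ are comparable within a factor $e^{Cn}$. So we may restrict each $s_i$ to $[e^{-n^2},1-e^{-n^2}]$ at negligible cost. Integrating proves (6.1).

The potential $\varphi_0/n$ is regular with simply connected droplet, so §5 applies to it. It remains to show that the $i$-th summand in (6.1) is the change in $\mathfrak F_n$ caused by opening the hole $U_i$.

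This change is local to $V_i$. For the energy term, two equilibrium measures $\mu_1,\mu_2$ of equal mass, with obstacle functions $\check\varphi_1,\check\varphi_2$, have energies differing by
$$\tfrac12\int(\check\varphi_1-\check\varphi_2)\,d(\mu_1+\mu_2).\tag{6.2}$$

### 6.2 Inversion

Fix $U=U_i$ and $V=V_i$ with $i\ge1$. Take the omitted point of $U$ to be $0$; we may assume $0\notin\Sigma$. Put $h=\log|z|^2$, and let primes refer to the coordinate $z'=1/z$. The substitution $\varphi'=\varphi-(n+1)h$ preserves $Z_n$.

The weight $\varphi_*'$ is closed of mass $n+1$. The potential $\varphi_i'/(n+1)$ is regular, and its droplet is the image of $\hat{\mathbb C}\setminus U$, which is simply connected. These potentials stay in a compact family as $n$ varies. We can therefore evaluate
$$\log Z_n(\varphi_i')=\log Z_{n+1}(\varphi_i')-\log H_{n+1}$$
by §5 and (3.8), and $\log Z_n(\varphi_*')$ by Lemma 6. The transformation rules are
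$$L'=L+2h,\qquad g'=g-h,\qquad u'=u+h.$$
On $\partial U$ we also have $h_y=-2-\mathcal Nh$ and $\langle h\rangle=2\langle g\rangle$. We go through the difference $\log Z_n(\varphi_i')-\log Z_n(\varphi_*')$ term by term. Stars refer to $\varphi_*$.

1. The energy difference (6.2) is invariant. So are the boundary terms containing $\gamma_U$, $\alpha_U$ and $B/\rho$.

2. The bulk and wall entropy terms acquire $-\int_Vh\,\Delta(n\check Q-\varphi_*)\,dA=\varphi_*(0)-n\check Q(0)$. This cancels the constant $n\check Q(0)$ from (3.8) and the constant $-\varphi_*(0)$ from Lemma 6.

3. The other term of (3.8) gives $\frac14\mathcal P'(u')+\langle u+g\rangle=\frac14\mathcal P_U(u)$, since $\varepsilon$ changes from $1$ to $-1$.

4. We have $-\frac1{16}\langle L'_y\rangle=-\frac1{16}\langle L_y\rangle+\frac14$.

5. Green's formula gives
$$\frac1{48}\int_{S'}|\nabla L'|^2dA-\Lambda(\varphi_*')=\frac1{48}\Big[\int_{S\cap V}|\nabla L|^2dA-\int_V|\nabla L_*|^2dA\Big]+\frac16\langle(L+h)h_y\rangle .$$
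Indeed, the circle $|z|=1/r$ contributes $\frac13(L_*(0)-2\log r)+o(1)$, which cancels the counterterms in $\Lambda$. Moreover $\mathcal P'(0)=\mathcal D(g-h)+2\langle g\rangle$ and $2\langle hg_y\rangle-\langle hh_y\rangle=\mathcal D(g-h)-\mathcal D(g)$. Hence
$$\langle(L+h)h_y\rangle+\langle L'g'_y\rangle-\mathcal P'(0)=\langle Lg_y\rangle-\mathcal P_U(0).$$

6. The numerical constants, including the one from item 4, add up to $c_*+\frac14-(2c_*+\frac14)=-c_*$.

So the $i$-th summand of (6.1) consists of the change in the energy, entropy and gradient terms, plus $\mathfrak B_U-c_*$. This is exactly the change in $\mathfrak F_n$, since opening a hole lowers $\chi$ by one. The error is $\tilde O(n^{-1/2})$, and $\tilde O(n^{-1})$ if $U$ is soft. This completes the proof of Theorem 1. ∎
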